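\documentclass[oneside,reqno,english]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bJ}{\mathbf J}
\newcommand{\tbJ}{\tilde{\mathbf J}}
\newcommand{\bX}{\mathbf X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\tmix}{t_{\rm mix}}
\DeclareMathOperator{\osc}{osc}
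\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Universality of spin glass dynamics on exponential time scales]{Spin glass dynamics on exponential time scales:\\ universality via complex conductances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\bf AMS (2020) Subject Classification:} Primary: 60K35. Secondary: 60J27, 60J60, 82C44.\newline
{\bf Keywords:} Universality, Spectral gap, Mixing time, Metastability, Spin glasses, Glauber dynamics, Langevin dynamics, Energy barriers.}

\begin{abstract}
Consider the Glauber dynamics, or the soft-spin Langevin dynamics, of a mixed $p$-spin glass on $N$ sites at any temperature. We show that the entire spectrum of the generator is universal on the exponential scale. Changing the law of the independent couplings, while keeping their means and variances, changes all the relaxation times simultaneously by a factor $e^{o(N)}$. Only Lindeberg's condition is assumed. In particular, the exponential rate of the mixing time of the Sherrington--Kirkpatrick model is the same for all i.i.d.\ couplings of mean zero and variance one. We also obtain universality of the depths of all energy valleys, of the percolation thresholds of level sets, and of the decay of equilibrium correlations at exponential times. The proof approximates each eigenvalue of a reversible chain by a function that has no zeros when the Hamiltonian is given a small imaginary part.
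\end{abstract}

\maketitle

\section{Introduction}

The dynamics of a mean-field spin glass on $N$ sites has two very different regimes. At times of order one the system descends its energy landscape, following dynamical mean-field equations. At times exponential in $N$ it crosses the barriers of that landscape. The second regime determines the spectral gap, the mixing time, and the lifetimes of metastable states. In this paper we show that these quantities are universal: their exponential rates depend on the couplings only through two moments.

For equilibrium quantities, universality is classical. The free energy of the Sherrington--Kirkpatrick (SK) model is insensitive to the law of the couplings~\cite{Tal,CH,Cha}. The reason is that $\log Z$ has bounded derivatives in each coupling, so that Lindeberg's replacement argument applies.

For dynamics, universality has been established in the first regime. Dembo, Lubetzky and Zeitouni~\cite{DLZ} treated asymmetric soft-spin Langevin dynamics; see~\cite{AH} for quantitative bounds. Dembo and Gheissari~\cite{DG}, whose work is our starting point, treated linearly interacting diffusions with symmetric or asymmetric couplings, and deduced universality of aging in the spherical SK model. Related theorems hold for message passing and gradient methods~\cite{BLM,CCM}. In these results the time horizon is fixed as $N\to\infty$. The methods follow the process through time, by a Taylor expansion of the semigroup, a change of measure, or an induction on the number of steps, and their errors grow with the horizon.

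In the second regime much less is known, even for Gaussian couplings. The exponential rate of the gap has been computed for the random energy model~\cite{FIKP}. For $p$-spin models, exponentially slow mixing was proved in~\cite{GJ,BJ,KW}, and for the low temperature SK model by Sellke~\cite{Sel}. These proofs exhibit one particular bottleneck. Such a bound can sometimes be carried over to other couplings, as is done in~\cite{Sel} under four moments. This does not compare the actual rates, since the worst bottleneck is unknown. (The universality in~\cite{BBC} is of a different kind, and compares Gaussian $p$-spin models with the random energy model.) To our knowledge, universality of the rate has not been proved before for the SK model.

There are clear obstacles to such a comparison. The logarithm of the gap is Lipschitz in the sup-norm of the Hamiltonian, but the Gaussian and $\pm1$ landscapes are at sup-distance of order $N$ under every coupling. Lindeberg's argument needs three bounded derivatives, whereas exponentially many eigenvalues lie exponentially close to one another, and may cross. Finally, the usual way of smoothing a minimum costs the logarithm of the number of competitors. Here the competitors are functions on $\{\pm1\}^N$, or paths in it, and that logarithm is itself exponential in $N$.

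We get around these obstacles by showing that the logarithm of each eigenvalue is within $O(N/n)$ of a smooth function whose derivatives are bounded in terms of $n$ alone. This is a deterministic statement about reversible chains on arbitrary graphs. It requires no knowledge of the landscape.

\subsection{Setup: reversible dynamics of mixed $p$-spin glasses}
Fix $P\ge2$, an inverse temperature $\beta>0$, and weights $\gamma_2,\dots,\gamma_P\ge0$, not all zero. Let $e$ range over the subsets of $\{1,\dots,N\}$ with $2\le|e|\le P$, and write $x_e=\prod_{i\in e}x_i$. Given couplings $\bJ=(J_e)$, the Hamiltonian is
\begin{equation}\label{eq:H}
H(x)=H_0(x)+\sum_e a_eJ_e\,x_e\,,\qquad a_e:=\gamma_{|e|}N^{-(|e|-1)/2}\,,\qquad x\in[-1,1]^N\,.
\end{equation}
Here $H_0$ is any non-random function with $|H_0(x)-H_0(y)|\le KN\|x-y\|_\infty$. It may include external fields, ferromagnetic terms, a double-well potential, or a soft spherical constraint. The SK model is the case $P=2$, $\gamma_2=1$.

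We consider two dynamics.
\begin{itemize}
\item \emph{Glauber dynamics} on $\{\pm1\}^N$. Each spin is resampled at rate one from its conditional law under $\pi(x)\propto e^{\beta H(x)}$.
\item \emph{Langevin dynamics} on $[-1,1]^N$. This is the diffusion $d\bX_t=\beta\nabla H(\bX_t)dt+\sqrt2\,d\mathbf B_t$ with normal reflection. Its Dirichlet form is $\int|\nabla f|^2d\pi$, where $d\pi\propto e^{\beta H}dx$.
\end{itemize}
In both cases the generator $L$ has discrete spectrum. We list the eigenvalues of $-L$ with multiplicity as $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$, and call $\tau_k:=1/\lambda_k$, $k\ge1$, the \emph{relaxation times}.

\medskip
\noindent\textbf{Notational comment.} We compare two arrays $\bJ$ and $\tbJ$, whose laws may depend on $N$. They are defined on a common probability space and are coupled in an arbitrary way. A tilde marks the objects built from $\tbJ$. The symbols $\bP,\bE$ refer to the couplings, and $\mathbf P_\pi,\mathbf E_\pi$ to the stationary dynamics given the couplings. Constants $C$ may depend on $\beta,K,P,(\gamma_p)$, but not on $N$ or $k$. We write $\log_+t=\log\max(t,1)$ and $\osc h=\max h-\min h$.

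\subsection{Main results}
Set $\psi(y)=\min(y^2,|y|^3)$ and
\[
\ell_N:=\frac1N\sum_e\bE\big[\psi(a_eJ_e)+\psi(a_e\tilde J_e)\big]\,.
\]

\begin{hypothesis}\label{hyp:1}
Each of $\bJ,\tbJ$ has independent entries of mean zero, and $\bE[J_e^2]=\bE[\tilde J_e^2]\le1$ for all $e$.
\end{hypothesis}

\begin{hypothesis}\label{hyp:2}
Lindeberg's condition holds: $\ell_N\to0$ as $N\to\infty$.
\end{hypothesis}

Since $\sum_ea_e^2\le CN$, dominated convergence shows that Hypothesis~\ref{hyp:2} holds for i.i.d.\ couplings drawn from any two fixed laws of finite variance.

\begin{maintheorem}\label{thm:spectrum}
Under Hypotheses~\ref{hyp:1}--\ref{hyp:2}, for every $\beta>0$ and for both Glauber and Langevin dynamics,
\begin{equation}\label{eq:main}
\lim_{N\to\infty}\frac1N\,\bE\Big[\max_{k\ge1}\big|\log_+\tau_k-\log_+\tilde\tau_k\big|\Big]=0\,.
\end{equation}
For Glauber dynamics, under Hypothesis~\ref{hyp:1} alone, the expectation in~\eqref{eq:main} is at most $C(N\ell_N^{1/3}+N^{2/3})$.
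\end{maintheorem}

For Glauber dynamics $-L$ is a sum of $N$ orthogonal projections. Hence $\tau_k\ge1/N$, and $\log_+$ may be replaced by $\log$. Let $\tmix$ denote its worst-case total variation mixing time, with threshold $1/4$.

\begin{maincor}\label{cor:mixing}
Under Hypotheses~\ref{hyp:1}--\ref{hyp:2}, $N^{-1}\bE|\log\tmix-\log\tilde t_{\rm mix}|\to0$ for every $\beta>0$.
\end{maincor}

\begin{proof}
Every reversible continuous-time chain satisfies $\tau_1\log2\le\tmix\le\tau_1\log(4/\min\pi)$; see~\cite[Chapter~20]{LP}. Here $\log(1/\min\pi)\le N\log2+\beta\osc H$, which has mean at most $CN$ by Lemma~\ref{lem:sup}. Jensen's inequality gives $\bE|\log\tmix-\log\tau_1|\le C\log N$, and Theorem~\ref{thm:spectrum} applies.
\end{proof}

With more moments, or with interactions of higher degree, universality persists on finer scales. Let $W_1$ denote the $1$-Wasserstein distance between the laws of two real random variables, and let $p$ be the smallest degree with $\gamma_p>0$.

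\begin{maintheorem}\label{thm:fine}
Assume Hypothesis~\ref{hyp:1}. Suppose that for some $m\ge2$ the first $m$ moments of $J_e$ and $\tilde J_e$ agree for every $e$, and that their absolute moments of order $m+1$ are at most $K$. Then, for Glauber dynamics,
\[
\max_k\,W_1(\log\tau_k,\log\tilde\tau_k)\le C_mN^{\alpha}\,,\qquad\text{where}\qquad\alpha=1-\frac{(p-1)(m-1)}{2(m+1)}\,.
\]
\end{maintheorem}

For the SK model this gives $\alpha=5/6$ when $m=2$, and $\alpha=3/4$ when comparing $\pm1$ with Gaussian couplings. For $p\ge7$ and $m=2$ the spectral gap is universal up to a factor of order one, at every temperature. For $p\ge8$ it is universal up to a factor $1+o(1)$.

We next turn to the autocorrelation $C_N(t)=N^{-1}\langle\bX_0,\bX_t\rangle$ of the stationary Glauber dynamics. For $q\ge0$, say that $\bJ$ \emph{decorrelates to $q$ by time $t_N$} if for some $c>0$,
\[
\lim_{N\to\infty}\bP\Big(\mathbf P_\pi\big(C_N(t_N)>q\big)\le e^{-cN}\Big)=1\,.
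\]

\begin{maintheorem}\label{thm:corr}
Assume Hypotheses~\ref{hyp:1}--\ref{hyp:2}, and let $t_N>0$ be any non-random sequence. If $\bJ$ decorrelates to $q$ by time $t_N$, then for every $\varepsilon>0$, $\tbJ$ decorrelates to $q+\varepsilon$ by time $e^{\varepsilon N}t_N$.
\end{maintheorem}

Our last result concerns the landscape itself. For $x\ne y$ in $\{\pm1\}^N$, the \emph{communication height} is
\begin{equation}\label{eq:height}
H(x,y):=\max_{\Gamma:\,x\to y}\ \min_{z\in\Gamma}H(z)\,,
\end{equation}
where $\Gamma$ ranges over nearest-neighbor paths of any length. Order the configurations by decreasing $H$, breaking ties by a fixed rule, and write $y\prec x$ if $y$ comes before $x$. Every $x$ but the first has a \emph{depth}
\begin{equation}\label{eq:depth}
\Delta(x):=H(x)-\max_{y\prec x}H(x,y)\ \ge 0\,.
\end{equation}
This is the barrier one must cross to reach a better configuration, and it vanishes unless $x$ is a local maximum. List the depths as $\Delta_1\ge\Delta_2\ge\cdots$. For $q\in[-1,1)$, let
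\[
H^{\rm perc}(q):=\max\big\{H(x,y):\langle x,y\rangle\le qN\big\}\,.
\]
This is the highest level at which a superlevel set of $H$ connects two points of overlap at most $q$.

\begin{maintheorem}\label{thm:landscape}
Under Hypotheses~\ref{hyp:1}--\ref{hyp:2}, for every $q\in[-1,1)$, as $N\to\infty$,
\[
\frac1N\,\bE\Big[\max_k|\Delta_k-\tilde\Delta_k|\Big]\to0\qquad\text{and}\qquad\frac1N\,\bE\big|H^{\rm perc}(q)-\tilde H^{\rm perc}(q)\big|\to0\,.
\]
\end{maintheorem}

\begin{rem}
These are comparison theorems. They show that if $N^{-1}\log\tau_1$ converges for Gaussian couplings, then it has the same limit for all the others. We do not prove that the limit exists. We also do not treat non-reversible dynamics, the hard spherical constraint, or the law at exponential times of the process started from the uniform measure.
\end{rem}

\subsection{Proof strategy}
A reversible chain is an electrical network, with masses $w=e^{\beta H}$ at the vertices and conductances $c$ on the edges. We give $\beta H$ an imaginary part of size at most $\varphi$. All masses and conductances then lie in the sector $\{|\arg z|\le\varphi\}$. Each non-zero eigenvalue is a ratio
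\[
\lambda=\frac{\sum_{\{x,y\}}c(x,y)|f(x)-f(y)|^2}{\sum_xw(x)|f(x)|^2}\,,
\]
so it satisfies $|\arg\lambda|\le2\varphi$. This holds however small $|\lambda|$ is, which is why the time scale never enters our estimates.

Individual eigenvalues are not analytic in $H$, but their symmetric functions are. With $s_k$ the $k$-th elementary symmetric polynomial, consider
\[
F_k=\frac{s_k(\tau_1^n,\tau_2^n,\dots)}{s_{k-1}(\tau_1^n,\tau_2^n,\dots)}\,.
\]
For real $H$ this is within a factor $2^N$ of $\tau_k^n$. For complex $H$ with $\varphi=1/(2n)$, we show that it stays in the right half-plane. Its logarithm is then analytic with bounded imaginary part, and so has bounded derivatives. Lindeberg's argument applies to $n^{-1}\log F_k$, with a total error of order $N/n+n^2N\ell_N$. We let $N\to\infty$ and then $n\to\infty$.

The ingredients are classical. Sectorial forms go back to Kato~\cite{Kato}. Analyticity in complex conductances is a standard tool in homogenization~\cite{GP} and underlies the half-plane property~\cite{COSW}. The identity we use for $s_k/s_{k-1}$ is of the kind introduced by Marcus and Lopes~\cite{ML}, and the replacement argument follows Chatterjee~\cite{Cha}. What is new is their combination into a smoothing of individual eigenvalues, Proposition~\ref{prop:smooth}, and its use for universality.

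\subsection{Applications}

\subsubsection{The dynamical transition and metastable states}
Call $\beta$ \emph{slow} if $\bP(\tau_1\ge e^{cN})\to1$ for some $c>0$. Ben Arous and Jagannath~\cite{BJ} define the dynamical transition as the infimum of the slow $\beta$. By Theorem~\ref{thm:spectrum}, the set of slow $\beta$ is universal. For instance, Sellke's theorem~\cite{Sel} that all large $\beta$ are slow for the Gaussian SK model holds for any i.i.d.\ couplings of mean zero and variance one.

Small eigenvalues are the standard way of counting metastable states~\cite{BK,BEGK}. Let $\mathcal N(a)=\#\{k:\tau_k\ge e^{aN}\}$. By Theorem~\ref{thm:spectrum}, for each $\varepsilon>0$, with probability tending to one,
\[
\tilde{\mathcal N}(a+\varepsilon)\le\mathcal N(a)\le\tilde{\mathcal N}(a-\varepsilon)\qquad\text{for all }a>\varepsilon\,.
\]

\subsubsection{Diluted spin glasses}
Take $P=2$, $\gamma_2=1$ and $d\ge1$. Let $J_e=\pm\sqrt{N/d}$ with probability $d/(2N)$ each, and $J_e=0$ otherwise. This is the Viana--Bray model: couplings $\pm d^{-1/2}$ on an Erd\H os--R\'enyi graph of average degree $d$. With $\tbJ$ Gaussian we have $\ell_N\le d^{-1/2}+CN^{-1/2}$, and therefore
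\[
\limsup_{N\to\infty}\frac1N\,\bE\big|\log\tmix^{\rm VB}-\log\tmix^{\rm SK}\big|\le Cd^{-1/6}\,.
\]
Thus the SK model gives the large degree limit of the mixing rate on sparse random graphs.

\subsubsection{Other sampling algorithms}
Proposition~\ref{prop:uniform} below holds on any finite connected graph. It therefore gives~\eqref{eq:main} for other reversible chains as well. Examples are Kawasaki dynamics at fixed magnetization, and parallel tempering with a fixed number of replicas. Replacing heat-bath rates by Metropolis rates changes each eigenvalue by at most a factor two.

\section{An invariance principle for sectorial functions}\label{sec:invariance}

In this section we identify a class of functions of the Hamiltonian to which Lindeberg's argument applies. Nothing here is specific to spin glasses.

\subsection{Networks}
Let $\Omega$ be the vertex set of a finite connected simple graph with $|\Omega|\ge2$. To $h\in\bR^\Omega$ we attach masses, conductances on the edges $x\sim y$, and a generator:
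\begin{equation}\label{eq:network}
w(x)=e^{h(x)},\qquad c(x,y)=\Big(\frac1{w(x)}+\frac1{w(y)}\Big)^{-1},\qquad L_hf(x)=\sum_{y\sim x}\frac{c(x,y)}{w(x)}\big(f(y)-f(x)\big)\,.
\end{equation}
On the hypercube, with $h=\beta H$, this is the Glauber generator. Set
\[
\cE_h(f)=\sum_{\{x,y\}:\,x\sim y}c(x,y)|f(x)-f(y)|^2\,,\qquad\cB_h(f)=\sum_xw(x)|f(x)|^2\,.
\]
The eigenvalues $\lambda_k(h)=1/\tau_k(h)$ of $-L_h$ are the min-max values of $\cE_h/\cB_h$. Replacing $h$ by $h'$ changes each of the two forms by at most a factor $e^{\|h-h'\|_\infty}$, so
\begin{equation}\label{eq:lip}
|\log\tau_k(h)-\log\tau_k(h')|\le2\|h-h'\|_\infty\,.
\end{equation}
Note that $c(x,y)$ lies between $\frac12\min(w(x),w(y))$ and $\min(w(x),w(y))$. Suppose a path on which $h\ge b$ joins $x$ to a zero of $f$. Erasing its loops and applying Cauchy--Schwarz gives
\begin{equation}\label{eq:path}
|f(x)|^2\le2|\Omega|e^{-b}\,\cE_h(f)\,.
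\end{equation}
Applying this to the functions that vanish at one fixed vertex, we find that
\begin{equation}\label{eq:crude}
\tau_1(h)\le2|\Omega|^2e^{\osc h}\,.
\end{equation}

\subsection{Sectorial functions}
For $\varphi\in(0,1]$, let $\cT_\varphi=\{h\in\bC^\Omega:\|\Im h\|_\infty<\varphi\}$.

\begin{defn}
A function $F:\bR^\Omega\to(0,\infty)$ is \emph{$\varphi$-sectorial} if it extends to an analytic function on $\cT_\varphi$ with $\Re F>0$.
\end{defn}

For example, the partition function $Z(h)=\sum_xe^{h(x)}$ is $1$-sectorial. The next lemma shows that the logarithm of any sectorial function obeys derivative bounds like those of $\log Z$.

\begin{lem}\label{lem:derivatives}
Let $F$ be $\varphi$-sectorial. For all $h,\theta\in\bR^\Omega$ with $\|\theta\|_\infty\le1$, all $t\in\bR$ and all $j\ge1$,
\[
\Big|\frac{d^j}{dt^j}\log F(h+t\theta)\Big|\le4\,j!\,\varphi^{-j}\,.
\]
\end{lem}

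\begin{proof}
It suffices to take $t=0$. With the principal branch of the logarithm, $G(z)=\log F(h+z\theta)$ is analytic for $|z|<\varphi$, and $|\Im G|<2$ there. For $\rho<\varphi$, the power series of $G$ gives
\[
G^{(j)}(0)=\frac{i\,j!}{\pi\rho^j}\int_0^{2\pi}\Im G(\rho e^{iu})\,e^{-iju}\,du\,.
\]
Take absolute values and let $\rho\uparrow\varphi$.
\end{proof}

\subsection{Replacing the couplings}
Fix $h_0\in\bR^\Omega$ and finitely many $\theta_e\in\bR^\Omega$ with $\|\theta_e\|_\infty\le1$. Consider
\begin{equation}\label{eq:random-h}
h=h_0+\sum_eY_e\theta_e\,,\qquad\tilde h=h_0+\sum_e\tilde Y_e\theta_e\,.
\end{equation}
Each of $(Y_e)$ and $(\tilde Y_e)$ is assumed to be independent and centered, with $\bE Y_e^2=\bE\tilde Y_e^2<\infty$. Set
\[
V=\sum_e\bE Y_e^2\,,\qquad\Lambda=\sum_e\bE\big[\psi(Y_e)+\psi(\tilde Y_e)\big]\,,\qquad\Lambda_m=\sum_e\bE\big[|Y_e|^{m+1}+|\tilde Y_e|^{m+1}\big]\,.
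\]

\begin{prop}\label{prop:invariance}
There is an absolute constant $C$ such that for every $\varphi$-sectorial $F$,
\begin{align}
W_1\big(\log F(h),\log F(\tilde h)\big)&\le2+C\varphi^{-3}\Lambda\,,\label{eq:inv-W}\\
\bE\big|\log F(h)-\log F(\tilde h)\big|&\le2+C\varphi^{-3}\Lambda+8\varphi^{-1}\sqrt V\,.\label{eq:inv-L1}
\end{align}
If the first $m$ moments of $Y_e$ and $\tilde Y_e$ agree for all $e$, then~\eqref{eq:inv-W} also holds with right-hand side $2+C_m\varphi^{-m-1}\Lambda_m$.
\end{prop}

\begin{proof}
Let $g_0:\bR\to\bR$ be $1$-Lipschitz. Let $g$ be its convolution with a fixed smooth probability density supported in $[-1,1]$. Then $|g-g_0|\le1$, and $|g^{(j)}|\le C_j$ for $j\ge1$.

The left side of~\eqref{eq:inv-W} depends only on the two laws, so we may take the two families independent. Replace the $Y_e$ by the $\tilde Y_e$ one at a time. At step $e$, condition on all the other variables. We must then compare $\bE u(Y_e)$ with $\bE u(\tilde Y_e)$, where $u(y)=g(\log F(h'+y\theta_e))$ for some fixed $h'\in\bR^\Omega$. Lemma~\ref{lem:derivatives} and the chain rule give $\|u^{(j)}\|_\infty\le C_j\varphi^{-j}$ for $j\ge1$. Hence
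\[
\big|u(y)-u(0)-u'(0)y-\tfrac12u''(0)y^2\big|\le\min\big(\|u''\|_\infty y^2,\|u'''\|_\infty|y|^3\big)\le C\varphi^{-3}\psi(y)\,.
\]
The quadratic polynomial has the same mean at $Y_e$ and at $\tilde Y_e$. Summing over $e$ and taking the supremum over $g_0$ proves~\eqref{eq:inv-W}. If $m$ moments agree, we expand $u$ to order $m$ instead, with remainder at most $C_m\varphi^{-m-1}|y|^{m+1}$.

Finally, $\log F(h)$ is $(4/\varphi)$-Lipschitz in each $Y_e$. By the Efron--Stein inequality its variance is at most $16\varphi^{-2}V$, and the same holds for $\tilde h$. Since~\eqref{eq:inv-W} bounds the difference of the means, \eqref{eq:inv-L1} follows for every coupling.
\end{proof}

\section{Universality of the spectrum}\label{sec:spectrum}

\subsection{A sectorial approximation to each eigenvalue}
The following deterministic statement is the main step of the paper.

\begin{prop}\label{prop:smooth}
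For all integers $n\ge1$ and $1\le k<|\Omega|$, there is a $\frac1{2n}$-sectorial function $F_{k,n}$ such that
\[
\Big|\frac1n\log F_{k,n}(h)-\log\tau_k(h)\Big|\le\frac{\log|\Omega|}{n}\qquad\text{for all }h\in\bR^\Omega\,.
\]
\end{prop}

For $0\le\alpha\le1$, let $S_\alpha=\{z\in\bC\setminus\{0\}:|\arg z|\le\alpha\}$. This set is closed under addition, inversion, and multiplication by positive numbers. In particular, for $h\in\cT_\varphi$ the formulas~\eqref{eq:network} make sense and are analytic in $h$, and all $w(x)$ and $c(x,y)$ lie in $S_\varphi$. The operator $-L_h$ kills constants, so it induces an operator $A_h$ on the quotient $\bC^\Omega/\bC\one$. For real $h$ the eigenvalues of $A_h$ are $\lambda_1,\dots,\lambda_{|\Omega|-1}$.

\begin{lem}\label{lem:eigenvalues}
If $\varphi\le\frac12$ and $h\in\cT_\varphi$, then every eigenvalue of $A_h$ lies in $S_{2\varphi}$.
\end{lem}

\begin{proof}
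Let $\lambda$ be an eigenvalue. Then $-L_hf=\lambda f+b\one$ for some non-constant $f$ and some $b\in\bC$. Since $\sum_xw(x)\ne0$, we may add a constant to $f$, changing $b$, so that $\sum_xw(x)f(x)=0$. The symmetry of $c$ gives $\sum_xw(x)L_hf(x)=0$, and hence $b=0$.

Now multiply the equation by $w(x)\overline{f(x)}$ and sum over $x$. This yields $\cE_h(f)=\lambda\cB_h(f)$. The graph is connected and $f$ is not constant, so both $\cE_h(f)$ and $\cB_h(f)$ lie in $S_\varphi$. Their ratio lies in $S_{2\varphi}$.
\end{proof}

For $\mu\in\bC^d$, let $s_k(\mu)=\sum_{|I|=k}\prod_{i\in I}\mu_i$, with $s_0=1$. Let $r_k=s_k/s_{k-1}$.

\begin{lem}\label{lem:ratio}
Let $1\le k\le d$.
\begin{enumerate}
\item If $\mu_1,\dots,\mu_d\in S_1$, then $s_{k-1}(\mu)\ne0$ and $r_k(\mu)\in S_1$.
\item If $\mu_1\ge\dots\ge\mu_d>0$, then $\mu_k/d\le r_k(\mu)\le d\mu_k$.
\end{enumerate}
\end{lem}

\begin{proof}
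We prove (1) by induction on $k$, for all $d\ge k$ at once. The case $k=1$ is clear, since $r_1=\sum_i\mu_i$. Let $k\ge2$, and let $\mu^{(i)}$ be $\mu$ with its $i$-th entry removed. By induction, $s_{k-1}(\mu)$, $s_{k-1}(\mu^{(i)})$ and $s_{k-2}(\mu^{(i)})$ are non-zero, and $r_{k-1}(\mu^{(i)})\in S_1$. We have the identities
\[
k\,s_k(\mu)=\sum_{i}\mu_i\,s_{k-1}(\mu^{(i)})\,,\qquad s_{k-1}(\mu)=s_{k-1}(\mu^{(i)})+\mu_i\,s_{k-2}(\mu^{(i)})\,.
\]
Dividing the $i$-th term of the first by the second gives
\[
k\,r_k(\mu)=\sum_{i=1}^d\Big(\frac1{\mu_i}+\frac1{r_{k-1}(\mu^{(i)})}\Big)^{-1}\in S_1\,.
\]

For (2), write $\mu_I=\prod_{i\in I}\mu_i$. A set $I$ of size $k-1$ misses some index $i\le k$. Hence
\[
k\,s_k=\sum_{|I|=k-1}\mu_I\sum_{i\notin I}\mu_i\ge\mu_k\,s_{k-1}\,.
\]
In the other direction, the largest index in a set of size $k$ is at least $k$. Splitting off that index gives $s_k\le s_{k-1}\sum_{i\ge k}\mu_i\le d\mu_k\,s_{k-1}$.
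\end{proof}

\begin{proof}[\textbf{\emph{Proof of Proposition~\ref{prop:smooth}}}]
Let $\varphi=1/(2n)$ and $h\in\cT_\varphi$. By Lemma~\ref{lem:eigenvalues}, $A_h$ is invertible and the eigenvalues of $A_h^{-n}$ lie in $S_{2n\varphi}=S_1$. Let $\mu(h)$ list them with algebraic multiplicity, and set $F_{k,n}(h)=r_k(\mu(h))$.

Up to sign, the numbers $s_j(\mu(h))$ are the coefficients of the characteristic polynomial of $A_h^{-n}$. They are therefore analytic on $\cT_\varphi$. By Lemma~\ref{lem:ratio}(1), $F_{k,n}$ is analytic there and takes values in $S_1$. For real $h$ we have $\mu_j=\tau_j^n$, and Lemma~\ref{lem:ratio}(2) gives the stated bound.
\end{proof}

We combine Propositions~\ref{prop:invariance} and~\ref{prop:smooth}. For $h,\tilde h$ as in~\eqref{eq:random-h}, and all $k$ and $n$,
\begin{equation}\label{eq:one-eigenvalue}
W_1\big(\log\tau_k(h),\log\tau_k(\tilde h)\big)\le C\Big(\frac{\log|\Omega|}n+n^2\Lambda\Big)\,.
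\end{equation}
If $m$ moments agree, then likewise
\begin{equation}\label{eq:one-eigenvalue-m}
W_1\big(\log\tau_k(h),\log\tau_k(\tilde h)\big)\le C_m\Big(\frac{\log|\Omega|}n+n^m\Lambda_m\Big)\,.
\end{equation}

\subsection{Controlling all eigenvalues at once}
There are too many eigenvalues for a union bound. We use their ordering instead.

\begin{prop}\label{prop:uniform}
Let $h,\tilde h$ be as in~\eqref{eq:random-h}, and let $R=\log(2|\Omega|^2)+\bE\osc h+\bE\osc\tilde h$. There is an absolute constant $C$ such that for every integer $n\ge1$ and every $\delta>0$,
\[
\bE\Big[\max_k\big|\log_+\tau_k(h)-\log_+\tau_k(\tilde h)\big|\Big]\le C\Big(\frac{\log|\Omega|}n+n^2\Lambda+\delta+\sqrt{V(1+R/\delta)}\Big)\,.
\]
\end{prop}

\begin{proof}
Let $U_k=\log_+\tau_k(h)$ and $u_k=\bE U_k$. Both are non-increasing in $k$, and $0\le u_k\le R$ by~\eqref{eq:crude}. By~\eqref{eq:lip} and the Efron--Stein inequality, $\Var U_k\le4V$.

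Group the indices $k$ according to the value of $\lfloor u_k/\delta\rfloor$. This gives at most $1+R/\delta$ non-random intervals. Let $\Xi$ be the maximum of $|U_k-u_k|$ over their endpoints, so that $\bE\,\Xi^2\le8V(1+R/\delta)$. If $k$ lies in the interval $[k_1,k_2]$, then
\[
u_k-\delta-\Xi\le U_{k_2}\le U_k\le U_{k_1}\le u_k+\delta+\Xi\,.
\]
Thus $\bE\max_k|U_k-u_k|\le\delta+\sqrt{8V(1+R/\delta)}$. The same holds for $\tilde h$. Finally, the positive part is $1$-Lipschitz, so~\eqref{eq:one-eigenvalue} bounds $|u_k-\tilde u_k|$ for every $k$.
\end{proof}

\subsection{Glauber dynamics}
We need only one estimate on the Hamiltonian~\eqref{eq:H}.

\begin{lem}\label{lem:sup}
Let $\mathsf L$ be the Lipschitz constant of $H$ on $([-1,1]^N,\|\cdot\|_\infty)$. Under Hypothesis~\ref{hyp:1}, $\bE\,\mathsf L\le CN$. In particular, $\bE\osc H\le CN$.
\end{lem}

\begin{proof}
The polynomial $Q=H-H_0$ is multilinear, so $\|Q\|_\infty$ is attained on $\{\pm1\}^N$. By symmetrization and the maximal inequality for Rademacher sums,
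\[
\bE\|Q\|_\infty\le2\sqrt{2\log2^{N+1}}\;\bE\Big[\Big(\sum_ea_e^2J_e^2\Big)^{1/2}\Big]\le CN\,.
\]
For $x,z\in[-1,1]^N$, the polynomial $t\mapsto Q(x+t(z-x))$ has degree at most $P$ and is bounded by $\|Q\|_\infty$ on $[0,1]$. Markov's inequality for polynomials gives $|\langle\nabla Q(x),z-x\rangle|\le2P^2\|Q\|_\infty$. Subtracting the case $z=0$ yields $\|\nabla Q(x)\|_1\le4P^2\|Q\|_\infty$. Hence $\mathsf L\le KN+4P^2\|Q\|_\infty$.
\end{proof}

For any finite $\Omega\subset[-1,1]^N$, the restriction $h$ of $\beta H$ to $\Omega$ has the form~\eqref{eq:random-h}, with $\theta_e(x)=x_e$ and $Y_e=\beta a_eJ_e$. In this case
\begin{equation}\label{eq:parameters}
V\le CN\,,\qquad\Lambda\le CN\ell_N\,,\qquad R\le CN+2\log|\Omega|\,.
\end{equation}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:spectrum} for Glauber dynamics}}]
We have $\ell_N\le C$, and we may assume $\ell_N>0$. Apply Proposition~\ref{prop:uniform} on $\Omega=\{\pm1\}^N$, with $n=\lceil\ell_N^{-1/3}\rceil$ and $\delta=N^{2/3}$. By~\eqref{eq:parameters}, the resulting bound is $C(N\ell_N^{1/3}+N^{2/3})$.
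\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:fine}}}]
There are at most $N^r$ couplings of degree $r$. Therefore
\[
\Lambda_m\le C_m\sum_{r=p}^PN^{r-(r-1)(m+1)/2}\le C_mN^{1-(p-1)(m-1)/2}=C_mN^{1-(m+1)(1-\alpha)}\,.
\]
With $n=\lceil N^{1-\alpha}\rceil$, both terms in~\eqref{eq:one-eigenvalue-m} are $O(N^\alpha)$.
\end{proof}

\section{The extension to Langevin dynamics}\label{sec:langevin}

We reduce the diffusion to a network with $e^{O(N)}$ vertices. Fix an integer $M\ge2$ and let $N\ge2$. Divide $[-1,1]^N$ into $M^N$ cubes $Q_u$ of side $\rho=2/M$, indexed by their centers $u$. Let $\Omega_M$ be the set of centers, with $u\sim v$ when $Q_u$ and $Q_v$ share a face.

Let $h$ be the restriction of $\beta H$ to $\Omega_M$. Write $\lambda_k^M=1/\tau_k^M$ for the eigenvalues of $-L_h$, with the convention $\tau_k^M=0$ for $k\ge M^N$. In this section $\lambda_k=1/\tau_k$ refers to the Langevin dynamics. Set $\eta=2\rho\beta\mathsf L$, with $\mathsf L$ as in Lemma~\ref{lem:sup}.

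\begin{lem}\label{lem:grid}
For all $k\ge1$, we have $|\log_+\tau_k-\log_+\tau_k^M|\le2\eta+\log(2NM^2)$.
\end{lem}

\begin{proof}
Let $w=e^{\beta H}$ on $[-1,1]^N$. The $\lambda_k$ are the min-max values of $\cE/\cB$ on the Sobolev space $H^1$, where $\cE(f)=\int|\nabla f|^2w$ and $\cB(f)=\int f^2w$. The weight $w$ changes by at most a factor $e^\eta$ over sup-distance $2\rho$.

We first pass from the grid to the cube. Take the indicators of the $M$ subintervals of $[-1,1]$, and interpolate them linearly over a window of width $\rho/N$ centered at each interior endpoint. This gives a partition of unity $(\chi_a)$, indexed by the midpoints $a$, with $\int\chi_a=\rho$. Given $g\in\bR^{\Omega_M}$, let
\[
f(x)=\sum_ug(u)\prod_{j=1}^N\chi_{u_j}(x_j)\,.
\]
We have $f=g(u)$ on a fraction at least $(1-1/N)^N\ge\frac14$ of $Q_u$. Hence $\cB(f)\ge\frac14e^{-\eta}\rho^N\cB_h(g)$.

For an edge $\{u,v\}$ in direction $i$, let $I_{uv}$ be the window between $u_i$ and $v_i$. By Jensen's inequality,
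\[
|\partial_if(x)|^2\le\frac{N^2}{\rho^2}\sum_{\{u,v\}\text{ in direction }i}|g(u)-g(v)|^2\,\one\{x_i\in I_{uv}\}\prod_{j\ne i}\chi_{u_j}(x_j)\,.
\]
On the support of the term indexed by $\{u,v\}$ we have $w(x)\le2e^\eta c(u,v)$. Integrating and summing over $i$ gives $\cE(f)\le2Ne^\eta\rho^{N-2}\cE_h(g)$. The map $g\mapsto f$ is linear and injective, so the min-max principle yields
\begin{equation}\label{eq:grid-1}
\lambda_k\le2NM^2e^{2\eta}\lambda_k^M\qquad\text{for }k<M^N\,.
\end{equation}

Conversely, given $f\in H^1$, let $g(u)$ be the Lebesgue average of $f$ over $Q_u$. For an edge in direction $i$, Cauchy--Schwarz gives $|g(u)-g(v)|^2\le\rho^{2-N}\int_{Q_u\cup Q_v}|\partial_if|^2$. The Poincar\'e inequality on a cube gives $\int_{Q_u}f^2\le\rho^Ng(u)^2+\rho^2\int_{Q_u}|\nabla f|^2$. Since $\rho\le1$, it follows that
\[
\rho^N\cE_h(g)\le2e^\eta\cE(f)\,,\qquad\cB(f)\le e^\eta\rho^N\cB_h(g)+e^{2\eta}\cE(f)\,.
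\]
Suppose $\lambda_k\le\frac12e^{-2\eta}$, and let $f$ lie in the span of the first $k+1$ eigenfunctions. Then $\cB(f)\le2e^\eta\rho^N\cB_h(g)$, so $f\mapsto g$ is injective on that span. Hence $k<M^N$ and $\lambda_k^M\le4e^{2\eta}\lambda_k$. Therefore
\begin{equation}\label{eq:grid-2}
\min(\lambda_k^M,1)\le4e^{2\eta}\min(\lambda_k,1)\,.
\end{equation}
If instead $\lambda_k>\frac12e^{-2\eta}$, then~\eqref{eq:grid-2} is trivial. The lemma follows from~\eqref{eq:grid-1} and~\eqref{eq:grid-2}.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:spectrum} for Langevin dynamics}}]
By Lemma~\ref{lem:sup}, $\bE\eta+\bE\tilde\eta\le CN/M$. Apply Lemma~\ref{lem:grid} to $\bJ$ and $\tbJ$, and Proposition~\ref{prop:uniform} on $\Omega_M$ with $\delta=N^{2/3}$. By~\eqref{eq:parameters} and Hypothesis~\ref{hyp:2}, for fixed $M$ and $n$,
\[
\limsup_{N\to\infty}\frac1N\,\bE\Big[\max_{k\ge1}\big|\log_+\tau_k-\log_+\tilde\tau_k\big|\Big]\le C\Big(\frac1M+\frac{\log M}n\Big)\,.
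\]
Let $n\to\infty$ and then $M\to\infty$.
\end{proof}

\section{Correlations and barriers: proofs of Theorems~\ref{thm:corr} and~\ref{thm:landscape}}

\subsection{Equilibrium correlations}
We first show that the resolvent gives sectorial functions, uniformly in time.

\begin{lem}\label{lem:resolvent}
Let $f:\Omega\to[0,\infty)$ be non-zero, and let $t>0$. Then
\[
F(h)=\sum_xw(x)f(x)\,\big[(I-tL_h)^{-1}f\big](x)
\]
is $\frac1{10}$-sectorial.
\end{lem}

\begin{proof}
Let $\varphi=\frac1{10}$ and $h\in\cT_\varphi$. Write $W=\operatorname{diag}(w)$, $A=W(I-tL_h)$ and $v=Wf$, so that $F=v^TA^{-1}v$. A subscript $0$ will denote the same objects evaluated at $\Re h$. The matrix $A$ is symmetric, with
\[
g^TAg'=\sum_xw(x)g(x)g'(x)+t\sum_{\{x,y\}:\,x\sim y}c(x,y)\big(g(x)-g(y)\big)\big(g'(x)-g'(y)\big)\,.
\]
In particular $A_0$ is positive definite. We have $|w/w_0-1|\le\varphi$ and $|c_0/c-1|\le\varphi$, whence $|c/c_0-1|\le2\varphi$. By Cauchy--Schwarz, $A=A_0^{1/2}(I+T)A_0^{1/2}$ with $\|T\|\le2\varphi$. So $A$ is invertible and $F$ is analytic on $\cT_\varphi$.

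The matrix $A_0^{-1}=(I-tL_{\Re h})^{-1}W_0^{-1}$ has non-negative entries. Since $f\ge0$, we also have $|v-v_0|\le\varphi v_0$ entrywise. Setting $z=A_0^{-1/2}v$ and $z_0=A_0^{-1/2}v_0$, we deduce that
\[
\|z-z_0\|^2=(v-v_0)^*A_0^{-1}(v-v_0)\le\varphi^2\|z_0\|^2\,.
\]
Now $F(h)=z^T(I+T)^{-1}z$ and $F(\Re h)=\|z_0\|^2>0$. Hence
\[
\Big|\frac{F(h)}{F(\Re h)}-1\Big|\le2\varphi+\varphi^2+(1+\varphi)^2\frac{2\varphi}{1-2\varphi}<1\,,
\]
and so $\Re F(h)>0$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:corr}}}]
Let $c$ be the constant with which $\bJ$ decorrelates, and let $s=\min(c,\varepsilon)$. Define
\[
G(t)=\mathbf E_\pi\big[e^{s\langle\bX_0,\bX_t\rangle}\big]\,,\qquad\Psi(t)=\int_0^\infty e^{-u}G(ut)\,du\,.
\]
For $a,b\in\{\pm1\}$ we have $e^{sab}=e^{-s}+(e^s-e^{-s})(\one\{a=b=1\}+\one\{a=b=-1\})$. Taking a product over the coordinates gives $e^{s\langle x,y\rangle}=\sum_jf_j(x)f_j(y)$, a finite sum with non-random, non-zero $f_j\ge0$. Thus
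\[
G(t)=\sum_j\langle f_j,e^{tL}f_j\rangle_\pi\,,\qquad\Psi(t)=\sum_j\langle f_j,(I-tL)^{-1}f_j\rangle_\pi\,.
\]
By the spectral theorem, $G$ is non-increasing and $G\le\Psi$.

Let $T_N=e^{\varepsilon N}t_N$. By Lemma~\ref{lem:resolvent}, $Z\,\Psi(T_N)$ is a $\frac1{10}$-sectorial function of $h=\beta H$. Applying~\eqref{eq:inv-L1} to this function and to $Z$, and using~\eqref{eq:parameters}, we get
\begin{equation}\label{eq:Psi}
\bE\big|\log\Psi(T_N)-\log\tilde\Psi(T_N)\big|\le C(N\ell_N+\sqrt N)=o(N)\,.
\end{equation}
Split the integral defining $\Psi(T_N)$ at $u=e^{-\varepsilon N}$. With probability tending to one,
\[
\Psi(T_N)\le e^{(s-\varepsilon)N}+G(t_N)\le e^{(s-\varepsilon)N}+e^{(s-c)N}+e^{sqN}\le3e^{sqN}\,.
\]
By~\eqref{eq:Psi}, with probability tending to one, $\tilde G(T_N)\le\tilde\Psi(T_N)\le e^{s(q+\varepsilon/2)N}$. On that event Markov's inequality gives $\mathbf P_{\tilde\pi}(\tilde C_N(T_N)>q+\varepsilon)\le e^{-s\varepsilon N/2}$.
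\end{proof}

\subsection{Depths of valleys}
On any connected graph, define $h(x,y)$ and the depths $\Delta_k(h)$ as in~\eqref{eq:height} and~\eqref{eq:depth}. The relation between depths and eigenvalues is classical in low temperature asymptotics; see, e.g.,~\cite{HS,BEGK}. We include a proof because we need explicit dependence on $|\Omega|$.

\begin{lem}\label{lem:depth}
For all $h\in\bR^\Omega$ and $1\le k<|\Omega|$, we have $|\log\tau_k(h)-\Delta_k(h)|\le\log(2|\Omega|^2)$.
\end{lem}

\begin{proof}
Let $x_0$ be the first vertex in the order $\prec$. Label the others $x_1,x_2,\dots$ so that $\Delta(x_j)=\Delta_j$.

Suppose $f$ vanishes at $x_0,\dots,x_{k-1}$. Any other vertex $x$ has depth at most $\Delta_k$. It is therefore joined to some $y\prec x$ by a path on which $h\ge h(x)-\Delta_k$. Since $h(y)\ge h(x)$, we may repeat this until we reach a zero of $f$, without going below $h(x)-\Delta_k$. By~\eqref{eq:path}, $w(x)f(x)^2\le2|\Omega|e^{\Delta_k}\cE_h(f)$. Such $f$ form a subspace of codimension $k$, so summing over $x$ gives $\tau_k\le2|\Omega|^2e^{\Delta_k}$.

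For the lower bound, suppose first that $\Delta_k>0$. For $0\le j\le k$, let $D_j$ be the component of $x_j$ in $\{h>h(x_j)-\Delta_k\}$. These sets are disjoint. Indeed, if $x_i\prec x_j$ and $D_i$ met $D_j$, then $D_i\subset D_j$, which would force $\Delta(x_j)<\Delta_k$. Every edge leaving $D_j$ has conductance at most $w(x_j)e^{-\Delta_k}$, and there are at most $|\Omega|^2/2$ edges. So for $f=\sum_{j=0}^kb_j\one_{D_j}$,
\[
\cE_h(f)\le|\Omega|^2e^{-\Delta_k}\sum_jb_j^2\,w(x_j)\le|\Omega|^2e^{-\Delta_k}\cB_h(f)\,.
\]
Such $f$ form a space of dimension $k+1$, and hence $\lambda_k\le|\Omega|^2e^{-\Delta_k}$. If $\Delta_k=0$, we use instead the bound $\cE_h\le2|\Omega|\cB_h$, which always holds.
\end{proof}

\subsection{Communication heights}
For $x\ne y$ and real $h$, let $\cC_{xy}(h)=\min\{\cE_h(f):f(x)=1,\ f(y)=0\}$ be the effective conductance.

\begin{lem}\label{lem:conductance}
The function $\cC_{xy}$ is $1$-sectorial, and $|\log\cC_{xy}(h)-h(x,y)|\le2\log|\Omega|$ for real $h$.
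\end{lem}

\begin{proof}
For $h\in\cT_1$, consider the equations $L_hf=0$ on $\Omega\setminus\{x,y\}$, with $f(x)$ and $f(y)$ prescribed. A solution with zero boundary values has $\cE_h(f)=0$. Since all conductances lie in $S_1$, it must vanish. So the problem with $f(x)=1$ and $f(y)=0$ has a unique solution, which is analytic in $h$. The current $-w(x)L_hf(x)$ is then analytic in $h$ as well. By summation by parts it equals $\cE_h(f)$, which lies in $S_1$. For real $h$ it equals $\cC_{xy}(h)$, by Dirichlet's principle. This proves the first claim.

For real $h$, \eqref{eq:path} gives $\cC_{xy}\ge e^{h(x,y)}/(2|\Omega|)$. For the upper bound, let $D=\{x\}\cup\{z\ne x:h(x,z)>h(x,y)\}$. This set does not contain $y$, and every edge leaving it has an endpoint at which $h\le h(x,y)$. Hence $\cC_{xy}\le\cE_h(\one_D)\le|\Omega|^2e^{h(x,y)}$.
\end{proof}

\begin{proof}[\textbf{\emph{Proof of Theorem~\ref{thm:landscape}}}]
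The statement does not involve $\beta$, so we are free to choose it. Apply Lemma~\ref{lem:depth} to $h=\beta H$ and $\tilde h=\beta\tilde H$ on $\{\pm1\}^N$. Together with Theorem~\ref{thm:spectrum}, this gives
\[
\limsup_{N\to\infty}\frac1N\,\bE\Big[\max_k|\Delta_k-\tilde\Delta_k|\Big]\le\frac{4\log2}\beta\,.
\]
Next, let $F$ be the sum of $\cC_{xy}$ over the pairs with $\langle x,y\rangle\le qN$. There are between $1$ and $4^N$ such pairs. By Lemma~\ref{lem:conductance}, $F$ is $1$-sectorial and $|\log F(\beta H)-\beta H^{\rm perc}(q)|\le4N\log2$. By~\eqref{eq:inv-L1} and~\eqref{eq:parameters},
\[
\limsup_{N\to\infty}\frac1N\,\bE\big|H^{\rm perc}(q)-\tilde H^{\rm perc}(q)\big|\le\frac{8\log2}\beta\,.
\]
Letting $\beta\to\infty$ in both bounds completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} M.~Arnese and K.~Hu. Quantitative propagation of chaos and universality for asymmetric Langevin spin glass dynamics. arXiv:2604.05234, 2026.

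\bibitem{BLM} M.~Bayati, M.~Lelarge, and A.~Montanari. Universality in polytope phase transitions and message passing algorithms. \emph{Ann. Appl. Probab.}, 25, 2015.

\bibitem{BBC} G.~Ben~Arous, A.~Bovier, and J.~\v{C}ern\'y. Universality of the REM for dynamics of mean-field spin glasses. \emph{Comm. Math. Phys.}, 282, 2008.

\bibitem{BJ} G.~Ben~Arous and A.~Jagannath. Spectral gap estimates in mean field spin glasses. \emph{Comm. Math. Phys.}, 361, 2018.

\bibitem{BK} G.~Biroli and J.~Kurchan. Metastable states in glassy systems. \emph{Phys. Rev. E}, 64, 2001.

\bibitem{BEGK} A.~Bovier, M.~Eckhoff, V.~Gayrard, and M.~Klein. Metastability and low lying spectra in reversible Markov chains. \emph{Comm. Math. Phys.}, 228, 2002.

\bibitem{CH} P.~Carmona and Y.~Hu. Universality in Sherrington--Kirkpatrick's spin glass model. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 42, 2006.

\bibitem{CCM} M.~Celentano, C.~Cheng, and A.~Montanari. The high-dimensional asymptotics of first order methods with random data. arXiv:2112.07572, 2021.

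\bibitem{Cha} S.~Chatterjee. A simple invariance theorem. arXiv:math/0508213, 2005.

\bibitem{COSW} Y.-B.~Choe, J.~G.~Oxley, A.~D.~Sokal, and D.~G.~Wagner. Homogeneous multivariate polynomials with the half-plane property. \emph{Adv. in Appl. Math.}, 32, 2004.

\bibitem{DG} A.~Dembo and R.~Gheissari. Diffusions interacting through a random matrix: universality via stochastic Taylor expansion. \emph{Probab. Theory Related Fields}, 180, 2021.

\bibitem{DLZ} A.~Dembo, E.~Lubetzky, and O.~Zeitouni. Universality for Langevin-like spin glass dynamics. \emph{Ann. Appl. Probab.}, 31, 2021.

\bibitem{FIKP} L.~R.~G.~Fontes, M.~Isopi, Y.~Kohayakawa, and P.~Picco. The spectral gap of the REM under Metropolis dynamics. \emph{Ann. Appl. Probab.}, 8, 1998.

\bibitem{GJ} R.~Gheissari and A.~Jagannath. On the spectral gap of spherical spin glass dynamics. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 55, 2019.

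\bibitem{GP} K.~Golden and G.~Papanicolaou. Bounds for effective parameters of heterogeneous media by analytic continuation. \emph{Comm. Math. Phys.}, 90, 1983.

\bibitem{HS} R.~Holley and D.~Stroock. Simulated annealing via Sobolev inequalities. \emph{Comm. Math. Phys.}, 115, 1988.

\bibitem{Kato} T.~Kato. \emph{Perturbation Theory for Linear Operators}. Springer, 1966.

\bibitem{KW} A.~Kouraich and S.~Warzel. Lower bound on the mixing time of $p$-spin glasses. arXiv:2605.14681, 2026.

\bibitem{LP} D.~A.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}. Second edition, American Mathematical Society, 2017.

\bibitem{ML} M.~Marcus and L.~Lopes. Inequalities for symmetric functions and Hermitian matrices. \emph{Canad. J. Math.}, 9, 1957.

\bibitem{Sel} M.~Sellke. Exponentially slow mixing of the low temperature SK model. arXiv:2511.22621, 2025.

\bibitem{Tal} M.~Talagrand. Gaussian averages, Bernoulli averages, and Gibbs' measures. \emph{Random Structures Algorithms}, 21, 2002.

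\end{thebibliography}

\end{document}
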